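# Convergence of the Mullins–Sekerka and volume-preserving mean curvature flows in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that global classical solutions of the Mullins–Sekerka problem converge to a fixed finite union of equal balls, in every dimension and without a priori bounds on the interface. The same holds through singularities for flat flows of the Mullins–Sekerka problem on a large torus and of volume-preserving mean curvature flow in Euclidean space. The limiting balls may touch. The proof rests on a Łojasiewicz inequality for the perimeter that allows bubbling and uses only the $L^1$ deviation of the mean curvature from a constant. Its range of exponents is optimal up to the endpoint.

## 1. Introduction

We work in dimension $n+1\ge3$. Let $P(E)$ be the perimeter of a set $E$, and let $H$ be the mean curvature of its boundary, with $H=n$ for the unit ball $B$. The two-phase Mullins–Sekerka problem is
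$$\partial_t\chi_{E(t)}=\Delta u,\qquad u=H\ \text{ on }\partial E(t). \tag{MS}$$
It is posed in a bounded domain with Neumann conditions for $u$, or on the flat torus $\mathbb T_R$ of side $R$. Volume-preserving mean curvature flow moves $\partial E(t)$ with normal velocity
$$V=-H+\overline H. \tag{VP}$$
Both flows preserve volume and decrease perimeter.

Singularities are handled by minimizing movements [LS, Ju, JMOS]. Given a time step $h$, let $E_k$ minimize
$$P(F)+\frac1{2h}\|\chi_F-\chi_{E_{k-1}}\|_{\dot H^{-1}(\mathbb T_R)}^2,\qquad\text{respectively}\qquad P(F)+\frac1h\int_F\operatorname{sd}_{E_{k-1}},$$
subject to $|F|=|E_0|$. Here sd is the signed distance. Put $E^h(t)=E_{\lfloor t/h\rfloor}$. A *flat flow* is an $L^1$ limit of $E^h(t)$ along a sequence $h\to0$.

### Previous results

Köhne, Prüss and Wilke [KPW, Theorem 5.2] proved that a connected interface evolving by (MS) exists globally and converges to a sphere, provided it stays bounded in $W_p^{4-4/p}$ and satisfies a uniform ball condition. For general data and without such hypotheses, the best results I know are the following.

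- In the plane, Julin, Morini, Ponsiglione and Spadaro [JMPS] proved exponential convergence of flat flows to unions of equal discs.
- In $\mathbb R^3$, Julin and Niinikoski [JN] proved that flat flows of (VP) approach unions of equal balls whose centres may depend on time.
- Julin, Morini, Oronzio and Spadaro [JMOS] proved the analogue for (MS) on large three-dimensional tori. For both flows they obtained exponential convergence to a fixed limit, assuming that the balls stay a positive distance apart. Arya, Jeon and Julin [AJJ] proved eventual smoothness for (VP) in that case.
- In higher dimensions convergence was known for special initial data, and for the discrete scheme of (VP) at fixed $h$ [MPS].

The obstruction lies in the available stability results for Alexandrov's theorem. These need control of $H-\lambda$ in $L^\infty$ [CM] or $L^n$ [JN, Sa], a positive lower bound on $H$ [DMMN], convergence of perimeters [DM], or other a priori information on the domain [Po]. A sharp $L^2$ inequality is known in $\mathbb R^3$ below the perimeter of two balls [JMOS]. Figalli and Zhang [FZ] proved one in all dimensions for sets that already have small excess with respect to one ball.

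### New results

Fix a volume $v>0$. Define $r_N$ by $N|B_{r_N}|=v$, and put $P_N=NP(B_{r_N})=N^{1/(n+1)}P_1$.

**Theorem 1.** *Let $n\ge2$, $|E(0)|=v$ and $P(E(0))\le M$. Let $E(t)$, $t\ge0$, be one of the following:*

*(A) a global classical solution of (MS) in a smooth bounded domain $\mathcal D$, with $\overline{E(t)}\subset\mathcal D$ for each $t$;*

*(B) a flat flow of (MS) on $\mathbb T_R$, where $R\ge R_0(n,v,M)$;*

*(C) a flat flow of (VP) in $\mathbb R^{n+1}$, starting from a bounded open set.*

*Then there is a union $E_\infty$ of $N$ disjoint open balls of radius $r_N$ such that*
$$|E(t)\triangle E_\infty|\to0,\qquad P(E(t))\to P_N .$$
*Moreover $\|\chi_{E(t)}-\chi_{E_\infty}\|=O(t^{-\alpha})$ for every $\alpha<1/(n-2)$, and for every $\alpha$ if $n=2$. The norm is that of $(H^1)^*$ in (A) and (B), and that of $L^1$ in (C).*

*If no two limiting balls touch, the convergence is exponential. In particular, if $P(E(0))<P_2$, the flow converges exponentially to one ball.*

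The geometric result behind this theorem concerns *admissible* sets. These are bounded open sets $E$, normalized so that $\partial E=\operatorname{spt}|D\chi_E|$, for which there exist $\Lambda,r_0>0$ with
$$P(E)\le P(G)+\Lambda|E\triangle G|$$
whenever $E\triangle G$ is compactly contained in a ball of radius $r_0$. Bounded $C^2$ sets are admissible, and so are the sets $E_k$, $k\ge1$, of both schemes. **No estimate below depends on $\Lambda$ or $r_0$.** Put $\Psi(s)=\min(|s|,s^2)$.

**Theorem 2.** *Given $n\ge2$ and $v,M>0$, there are $R_0,\delta_0,C>0$ with the following property. Let $E$ be admissible in $\mathbb R^{n+1}$, or in $\mathbb T_R$ with $R\ge R_0$. Suppose that $|E|=v$, $P(E)\le M$, and that for some $\lambda\in\mathbb R$*
$$\delta:=\int_{\partial^*E}|H-\lambda|\,d\mathcal H^n\le\delta_0 .$$
*Then there are $N\ge1$ and points $x_1,\dots,x_N$ such that:*

*(a) $\ \big|E\triangle\bigcup_iB_{r_N}(x_i)\big|+|P(E)-P_N|+|\lambda-n/r_N|\le C\delta$.*

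*(b) For every $1<\theta<\frac n{n-1}$, $\ P(E)-P_N\le C(n,v,M,\theta)\,\delta^\theta$.*

*(c) If $|x_i-x_k|\ge2r_N+\kappa$ for all $i\neq k$, where $\kappa>0$, then*
$$|P(E)-P_N|\le C(n,v,M,\kappa)\int_{\partial^*E}\Psi(H-\lambda)\,d\mathcal H^n .$$

Ellipsoids show that the powers in (a) and (c) are optimal. A ball together with a distant ball of small radius $s$ has $\delta\asymp s^{n-1}$ and $P-P_1\asymp s^n$, so (b) fails for $\theta>n/(n-1)$.

Theorem 1 is new already in $\mathbb R^3$, where it proves convergence without the separation hypothesis of [JMOS]. It does not assert that classical solutions are global, or that the convergence is smooth.

The main new device is to compare $E$ with solutions of obstacle problems inside $E$. This yields a maximum principle that tolerates $L^1$ errors (§3), and it separates balls that touch (§6). The rigidity argument in §3 is of Heintze–Karcher type, as in [DM, JN]. The sheet counting in §4 adapts ideas of Allard [All] and Brakke [Br]. Section 7 builds on Schätzle [Sch] and Meyers–Ziemer [MZ]. Applying a geometric inequality to the discrete scheme follows [JMPS].

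## 2. Preliminaries

For an admissible set $E$, write $\mu=\mathcal H^n\llcorner\partial^*E$ and let $\nu$ be the outer normal. The reduced boundary is a relatively open $C^{1,\alpha}$ hypersurface, and $\mathcal H^n(\partial E\setminus\partial^*E)=0$ [Ma, Part III]. There is $H\in L^\infty(\mu)$ with
$$\int\operatorname{div}^TX\,d\mu=\int HX\cdot\nu\,d\mu \tag{2.1}$$
for all Lipschitz fields $X$. The superscript $T$ denotes tangential derivatives. By elliptic regularity, the local graph functions belong to $W^{2,2}$.

Put $w=(|H|-2n)_+$, so that $w\le\Psi(H-n)\le|H-n|$. Put also $\sigma=P(B)=(n+1)|B|$ and $\Theta(x,r)=\mu(B_r(x))/(\omega_nr^n)$. We use Allard's regularity theorem and three further standard facts [All, Si].

1. *Monotonicity.* In distributions, $\frac d{dr}\big(r^{-n}\mu(B_r(x))\big)\ge-r^{-n}\int_{B_r(x)}|H|\,d\mu$.

2. *The Michael–Simon inequality.* For Lipschitz $\varphi\ge0$,
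$$\int\varphi\,d\mu\le C(n)\,\mu(\varphi>0)^{1/n}\int\big(|\nabla^T\varphi|+(1+w)\varphi\big)\,d\mu. \tag{2.2}$$
A partition of unity gives this uniformly on tori of side at least $20$.

3. *Compactness and parity.* Suppose $\mu_j$ and $|H_j|\mu_j$ are locally uniformly bounded. Along a subsequence, $E_j\to E$ in $L^1_{\rm loc}$ and the boundaries converge to an integral varifold. By White [Wh, Theorem 1.2], its multiplicity is odd a.e. on $\partial^*E$ and even a.e. elsewhere.

**Lemma 2.1 (good points).** *Let $P(E)\le M$ and $\ell,\eta\in(0,1]$. Let $b\ge\ell w\mu$ be a measure of total mass $\beta\le\eta\ell^n$. Call $x\in\partial^*E$ good if $b(B_r(x))\le\eta r^n$ for all $r>0$. The points that are not good have $\mu$-measure at most $C(n,M)\beta/\eta$. At a good point,*
$$e^{2nr}\Theta(x,r)\le e^{2nr'}\Theta(x,r')+C(n)\eta\qquad(0<r<r'\le1). \tag{2.3}$$

*Proof.* If $b(B_s(x))\le\eta s^n$ for all $s>r$, then
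$$\int_r^1s^{-n}\int_{B_s(x)}w\,d\mu\,ds\le\frac\eta\ell\int_0^\infty\min(1,\ell/s)^n\,ds\le2\eta .$$
Monotonicity then gives (2.3).

If $x$ is not good, let $r_x\le\ell$ be the supremum of the radii that violate the condition. Then $b(B_{r_x}(x))\ge\eta r_x^n$. The preceding estimate gives $\mu(B_{5r_x}(x))\le Cr_x^n$. Vitali's covering lemma finishes the proof. ∎

**Lemma 2.2 (obstacle problem).** *Let $E$ be admissible, $U$ smooth and bounded, and $\psi$ Lipschitz. Let $F$ minimize $P(F)-\int_F\psi$ among subsets of $E\cap U$. Then $F$ is admissible. Almost everywhere on $\partial^*F$ we have $H_F\le\psi$, and*
$$(\nu_F,H_F)=(\nu_E,H_E)\ \text{on }\partial E,\qquad H_F=H_U\ \text{on }\partial U,\qquad H_F=\psi\ \text{elsewhere}.$$

*Proof.* Let $G$ differ from $F$ only in a small ball. Submodularity of perimeter and admissibility of $E$ give
$$P(G\cap E)\le P(G)+P(E)-P(G\cup E)\le P(G)+\Lambda|G\setminus E|.$$
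The same applies to intersection with $U$. Comparing $F$ with $G\cap E\cap U$ shows that $F$ is admissible.

Inward variations of the local graphs give $H_F\le\psi$. Two-sided variations give equality in $E\cap U$. At a common regular boundary point, nested sets have the same normal. Finally, the derivatives of two $W^{2,2}$ functions up to second order agree a.e. where the functions agree. ∎

## 3. Compactness with an $L^1$ error

**Proposition 3.1.** *Let $E_j$ be admissible in $\mathbb R^{n+1}$, or in tori whose sides tend to infinity. Suppose that volumes and perimeters are bounded and that $\int|H_j-n|\,d\mu_j\to0$. If $E_j\to E$ and $\mu_j\rightharpoonup\mu$ locally in $\mathbb R^{n+1}$, then $E$ is a finite, possibly empty, union of disjoint unit balls, and $\mu=|D\chi_E|$.*

*Proof.* **Step 1: the limit varifold.** The limit varifold is integral, has finite mass, and has first variation $X\mapsto n\int_E\operatorname{div}X$. Since $|D\chi_E|\le\mu$, its mean curvature is bounded by $n$. By monotonicity, its support $K$ is compact and rectifiable, and $\mu(B_r(x))\gtrsim r^n$ for $x\in K$ and $r\le1$.

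We may therefore take $E$ to be a union of bounded components of $\mathbb R^{n+1}\setminus K$. The field $X=x$ gives
$$\mu(\mathbb R^{n+1})=(n+1)|E|. \tag{3.1}$$

**Step 2: a maximum principle.** *Let $U$ be smooth and bounded, $y\in K\cap\partial U$, and $\overline U\subset E\cup\{y\}$. Then $H_U(y)\ge n$.*

Suppose $H_U(y)<n$. Let $s$ be the signed distance to $\partial U$, negative in $U$. Choose a smooth field $\xi$ with $|\xi|\le1$ and $\xi=\nabla s$ near $\partial U$. Put $\psi=\operatorname{div}\xi-s$. For $G\subset U$, the divergence theorem gives
$$P(G)-\int_G\psi\ \ge\ P(U)-\int_U\psi+\int_{U\setminus G}|s|. \tag{3.2}$$

Let $U_\tau,s_\tau,\psi_\tau$ be the translates by $\tau\nu_U(y)$, where $\tau>0$ is small. Then $y\in U_\tau$. Since $\psi(y)<n$, the compact set $\overline U\cap\{\psi\ge n\}$ lies in $E$. So does its translate, whose $\mu_j$-measure therefore tends to zero.

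Let $F_j$ minimize $P(F)-\int_F\psi_\tau$ in $E_j\cap U_\tau$. By Lemma 2.2,
$$\int_{\partial^*F_j}|H_{F_j}-\psi_\tau|\le\int_{\overline U_\tau}(\psi_\tau-H_j)_+\,d\mu_j\to0 .$$
Along a subsequence, $F_j\to F^\tau$, and the boundaries converge to an integral varifold $W^\tau$. Its first variation is $X\mapsto\int_{\partial^*F^\tau}\psi_\tau X\cdot\nu$, so its mean curvature is bounded independently of $\tau$.

The set $\{s<-\tau\}$ lies in $U_\tau$ and is compactly contained in $E$. Using $E_j\cap\{s<-\tau\}$ as a competitor, we get
$$\|W^\tau\|(\mathbb R^{n+1})-\int_{F^\tau}\psi_\tau\le P(U)-\int_U\psi+o(1)\qquad(\tau\to0).$$
Together with (3.2) and $\|W^\tau\|\ge|D\chi_{F^\tau}|$, this shows that $F^\tau\to U$ and $\|W^\tau\|\rightharpoonup\mathcal H^n\llcorner\partial U$.

Fix $\tau$ small. By monotonicity and Allard's theorem, $W^\tau$ is a multiplicity-one graph over $\partial U$. It bounds $F^\tau$ and has mean curvature $\psi_\tau$, so it is $C^2$. Let $-a\le0$ be the minimum of $s_\tau$ on it. At a minimum point, $\{s_\tau<-a\}$ touches the graph from inside. Hence $\Delta s_\tau+a=\psi_\tau\le\Delta s_\tau$ there. Thus $a=0$, $F^\tau=U_\tau$, and $W^\tau$ is supported on $\partial U_\tau$.

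Choose $B_{2\rho}(y)\Subset U_\tau$. We have shown that
$$|B_{2\rho}(y)\setminus F_j|+P(F_j;B_{2\rho}(y))\to0 .$$
Let $x\in\partial^*E_j\cap B_\rho(y)$, with $j$ large. The fraction of $B_r(x)$ outside $F_j$ has lower limit at least $1/2$ as $r\to0$, and it is below $1/4$ at $r=\rho$. At some radius it equals $1/4$. There the relative isoperimetric inequality gives $P(F_j;B_r(x))>\eta r^n$, with $\eta=\eta(n)$.

So no such $x$ is good in Lemma 2.1, applied with $\ell=1$ and $b=w_j\mu_j+|D\chi_{F_j}|\llcorner B_{2\rho}(y)$. It follows that $\mu_j(B_\rho(y))\to0$, which contradicts $y\in K$.

**Step 3: the distance function.** The function $D=\operatorname{dist}(\cdot,K)$ is locally semiconcave in $E$. Let $x_0\in E$ be a point of twice differentiability. Put $D_0=D(x_0)$, and let $y\in K$ be the nearest point to $x_0$. Let $\varphi$ be the second-order Taylor polynomial of $D$ at $x_0$, minus $\epsilon|x-x_0|^2$.

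Orient $\{\varphi=D_0\}$ by $\mathbf n=-\nabla\varphi/|\nabla\varphi|$, and let $\kappa_i$ be its principal curvatures at $x_0$. Since $D\le|\cdot-y|$, we have $1+D_0\kappa_i>0$. Since $D$ is affine on $[x_0,y]$, we have $\sum\kappa_i=-\Delta D(x_0)+2n\epsilon$.

The map $(x,r)\mapsto x+r\mathbf n(x)$, for $x$ in this level set, is a diffeomorphism near $(x_0,D_0)$. Because $\varphi<D$ in a punctured neighbourhood of $x_0$, it sends $\{r\le D_0\}$ into $E\cup\{y\}$. Apply Step 2 to a small smooth domain inside this image whose boundary agrees near $y$ with the parallel surface $r=D_0$. We obtain
$$\sum_i\frac{\kappa_i}{1+D_0\kappa_i}\ge n .$$
By Jensen's inequality, $D_0<1$ and $(1-D_0)\sum\kappa_i\ge n$. Let $\epsilon\to0$. The singular part of $\Delta D$ is nonpositive, so $\phi=\frac12(1-D)^2$ satisfies
$$\Delta\phi=1-(1-D)\Delta D\ge n+1\quad\text{as measures in }E. \tag{3.3}$$

**Step 4: rigidity.** Let $K_a$ be the $a$-neighbourhood of $K$. Rectifiability and the lower density bound give $|K_a|/a\to2\mathcal H^n(K)$ [AFP, Theorem 2.104]. Lower semicontinuity of total variation, applied to $(1-\operatorname{dist}(\cdot,E)/a)_+$, gives $\liminf|K_a\setminus E|/a\ge P(E)$.

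Test $\Delta\phi$ with $\min((D-a')_+/a,1)$, and let first $a'\to0$ and then $a\to0$. This yields
$$\Delta\phi(E)\le\limsup_{a\to0}\frac{|K_a\cap E|}a\le2\mathcal H^n(K)-P(E)\le\mu(\mathbb R^{n+1}).$$
The last inequality holds because, by parity, the multiplicity is at least two a.e. on $K\setminus\partial^*E$.

By (3.1) and (3.3), $\Delta\phi=n+1$, so $\phi$ is smooth. Taking the Laplacian of $|\nabla\phi|^2=2\phi$ gives $|\nabla^2\phi|^2=n+1$, and hence $\nabla^2\phi=I$. On each component of $E$ we get $D=1-|x-z|$ for some $z$, so that component is $B_1(z)$. Finally (3.1) gives $\mu(\mathbb R^{n+1})=P(E)$, and so $\mu=|D\chi_E|$. ∎

From now on we usually suppress the index $j$. The symbols $O$, $o$, $\lesssim$ refer to $j\to\infty$, with constants independent of $j$.

**Definition.** A *bubbling sequence* consists of admissible sets $E$, positive numbers $\delta\to0$, and centres $x_1,\dots,x_N$, with $N\ge1$ fixed. The ambient spaces are $\mathbb R^{n+1}$ or tori of side at least $20N$. With $\Omega=\bigcup_iB_1(x_i)$, we require
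$$\int|H-n|\,d\mu\le\delta,\quad|x_i-x_k|\ge2-o(1)\ \ (i\ne k),\quad|E\triangle\Omega|\to0,\quad P(E)\to N\sigma .$$
By lower semicontinuity and convergence of the total mass, $\mu$ is then weakly asymptotic to the area measure of the spheres.

**Proposition 3.2.** *Let $E_j$ be admissible in $\mathbb R^{n+1}$, or in tori whose sides tend to infinity. Suppose $|E_j|=v$, $P(E_j)\le M$ and $\int|H_j-\lambda_j|\,d\mu_j\to0$. Along a subsequence, $\lambda_j\to\lambda>0$ and $(\lambda_j/n)E_j$ is a bubbling sequence.*

*Proof.* Summing the relative isoperimetric inequality over a covering of bounded overlap shows that some unit ball contains a volume $\gtrsim1$ of $E_j$. After translations, a local limit $E$ has $0<|E|\le v$. Inserting in (2.1) a field with $\int_E\operatorname{div}X\ne0$ shows that $\lambda_j$ is bounded. As in Step 1 above, a limit $\lambda$ satisfies $n\mu(\mathbb R^{n+1})=(n+1)\lambda|E|$, so $\lambda>0$. Rescale so that $\lambda_j=n$.

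By Proposition 3.1, every nonzero local limit of translates is a union of unit balls and has mass at least $\sigma$. Extract such limits at mutually diverging positions until none remains. This takes finitely many steps. Let $\Omega_j$ be the union of the balls obtained.

Then $\mu_j(B_1(p))+|E_j\cap B_1(p)|\to0$ uniformly for $\operatorname{dist}(p,\Omega_j)\ge2$. Sum (2.2), applied to cutoffs, and the relative isoperimetric inequality over a covering of bounded overlap. This shows that the perimeter and volume of $E_j$ in $\{\operatorname{dist}(\cdot,\Omega_j)\ge3\}$ tend to zero. ∎

## 4. Counting sheets

Fix a bubbling sequence and $0<\gamma<1/(n-1)$. Put
$$f_i=|x-x_i|-1,\quad\xi_i=\nabla f_i,\quad c_i=\xi_i\cdot\nu,\quad d=\min_i|f_i|,\quad m(a)=\mu(d>a).$$
No point is within $1/10$ of three of the balls. Also, for $i\ne k$ and small $a$,
$$|f_i|,|f_k|\le a\ \text{ and }\ |x_i-x_k|\ge2-a\quad\Longrightarrow\quad|\xi_i+\xi_k|^2\le12a, \tag{4.1}$$
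because the hypotheses give $|\xi_i-\xi_k|\ge2-3a$.

**Lemma 4.1 (volume).** *Suppose $\ell\le10^{-4}$, $|x_i-x_k|\ge2-\ell$ for $i\ne k$, and $m(\ell)=o(\ell^n)$. Then*
$$|(E\triangle\Omega)\cap\{d>3\ell\}|\lesssim\ell\,m(\ell).$$

*Proof.* For $d(x)>2\ell$, let $p(x)$ be the fraction of $B_\ell(x)$ occupied by $E\triangle\Omega$. The relative isoperimetric inequality gives
$$\min(p,1-p)\lesssim\ell^{-n}\mu(B_\ell(x))=o(1).$$

Every such $x$ can be joined within $\{d>2\ell\}$ to $\{d\ge10^{-3}\}$. Inside a ball, move towards its centre and use (4.1). Outside, move a distance $1/20$ away from the nearby centre, or away from the line through the two nearby centres.

Near the endpoint, $p<1/2$ somewhere, since $|E\triangle\Omega|\to0$. By continuity, $p<1/2$ throughout $\{d>2\ell\}$. Now integrate the displayed inequality over this set. ∎

**Lemma 4.2 (height).** *Let $\delta\lesssim q\to0$ and $\ell\asymp q^\gamma$. Suppose $m(\ell)\lesssim q/\ell$, and suppose that for every fixed $L$*
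$$\int_{\ell<d<L\ell}|\nabla^Td|^2\,d\mu\lesssim_Lq\ell .$$
*Then $m(L\ell)\lesssim q\ell$ for some fixed $L$.*

*Proof.* For $a=\ell,2\ell,\dots$, apply (2.2) to $\min((d-a)_+/\ell,1)$. This gives
$$m(a+\ell)\lesssim_{a/\ell}m(a)^{1/n}\Big(\big(m(a)q/\ell\big)^{1/2}+m(a)+q\Big).$$
As long as $q\ell\le m(a)\lesssim q/\ell$, the right side is $\lesssim(q\ell^{1-n})^{1/n}m(a)$. The factor $q\ell^{1-n}$ is comparable to a positive power of $q$. So a bounded number of steps suffices. ∎

**Lemma 4.3 (sheets).** *Let $\ell\to0$ and $|x_i-x_k|\ge2-\ell$ for $i\neq k$. Define the tilt by $\mathfrak t=\min\{1-c_i^2:|f_i|\le\ell\}$ on $\{d\le\ell\}$, and by $\mathfrak t=1$ elsewhere. Suppose*
$$\beta:=\int(\mathfrak t+\ell w)\,d\mu=o(\ell^n).$$
*Then there are measurable sets $\Gamma_i\subset\partial^*E\cap\{|f_i|\le20\ell,\ c_i>1/2\}$ such that $\xi_i$ is injective on $\Gamma_i$ and $\mu(\partial E\setminus\bigcup_i\Gamma_i)\lesssim\beta$.*

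*Proof.* Use Lemma 2.1 with $b=(\mathfrak t+\ell w)\mu$. For $\omega\in\mathbb S^n$, let $I_i(\omega)=\{x_i+r\omega:|r-1|\le20\ell\}$.

**Step 1.** *For some fixed $\eta>0$ and all large $j$, no segment $I_i(\omega)$ contains three good points.*

Otherwise there is a subsequence with $\eta\to0$ and such points $y,y',y''$. Label them so that $a=|y-y'|$ is the least of their mutual distances, and put $a'=|y-y''|\le40\ell$. We may assume that $\omega$ and $a/a'$ converge.

Blow up $\mu$ at $y$, at either scale $r=a$ or $r=a'$. By (2.3) the masses are locally bounded. In a ball of radius $L$, the rescaled first variation is $O(L^n(r+\eta r/\ell))\to0$. By goodness and (4.1), the rescaled integrals of $1-(\nu\cdot\omega)^2$ tend to zero locally.

Testing with fields perpendicular to $\omega$ now shows that every limit measure is a product $\mathcal H^n\times\varsigma$ on $\omega^\perp\times\mathbb R$. Its density at a point is the corresponding atom of $\varsigma$. Its density at infinity is $\varsigma(\mathbb R)$. By (2.3), each limit of good points gives an atom of mass at least one.

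If $a/a'\not\to0$, there are three distinct atoms at scale $a'$. If $a/a'\to0$, the density at infinity at scale $a$ is at least two. By (2.3), the limit at scale $a'$ then has an atom of mass at least two at $y$, and it has another atom at $y''$. In both cases $\varsigma(\mathbb R)\ge3$ at scale $a'$.

Using (2.3) again, $\liminf\Theta(y,r')\ge3e^{-2nr'}$ for every fixed small $r'$. But at most two spheres meet $B_{r'}(y)$, so $\limsup\Theta(y,r')\le2+O(r')$. This is a contradiction.

**Step 2.** Decrease $\eta$ and discard a null set of good points. By Lebesgue differentiation, we may then assume $\mathfrak t\le1/4$ at every good point. Thus good points satisfy $d\le\ell$, and by (4.1) they satisfy $|c_i|>1/2$ whenever $|f_i|\le20\ell$.

Call $I_i(\omega)$ *exceptional* if it contains a point of $\partial E$ that is not good, or if it meets $(E\triangle\Omega)\cap\{d>3\ell\}$ in length at least $\ell$. By Lemmas 2.1 and 4.1, the exceptional directions have measure $\lesssim\beta$. The Jacobian of $\xi_i$ on $\partial^*E$ is $|c_i|(1+f_i)^{-n}$. By Step 1 and the area formula, the good points on exceptional segments also have measure $\lesssim\beta$.

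Let $\Gamma_i$ consist of the good points with $c_i>0$ on nonexceptional segments $I_i(\omega)$. Such a segment crosses $\partial E$ transversally at most twice, and exits from $E$ alternate with entries. So $\xi_i$ is injective on $\Gamma_i$.

It remains to show that a good point $y$ lying on no exceptional segment belongs to some $\Gamma_k$. Choose $i$ with $|f_i(y)|\le\ell$. We may assume $c_i(y)<0$. If $|f_k(y)|\le20\ell$ for some $k\ne i$, then $y\in\Gamma_k$ by (4.1).

Otherwise $f_k(y)>20\ell$ for all $k\neq i$. The nonexceptional segment $I_i(\xi_i(y))$ then contains a point of $E$ with $-5\ell<f_i<-3\ell$, and a point outside $E$ with $3\ell<f_i<5\ell$. So the entry $y$ is both preceded and followed by an exit. This contradicts Step 1. ∎

## 5. Separated balls

Put $J(E)=P(E)-n|E|$, so that $J(B)=|B|$. In this section assume $|x_i-x_k|\ge2+4\rho$ for $i\neq k$, with $\rho\in(0,1/4)$ fixed. This is no restriction if $N=1$.

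On $\{d<\rho\}$ we drop the index from $f,\xi,c$ and write $r=1+f$. Put $\hat d=\min(d,\rho)$ and
$$Q=\int\hat d^{\,2}\,d\mu+\int_{d<\rho}(1-c)\,d\mu .$$

**Proposition 5.1.** *After moving the centres by $o(1)$, there is a fixed $L$ such that*
$$|E\triangle\Omega|\lesssim\delta,\qquad Q+m(L\delta^\gamma)\lesssim\delta^{1+\gamma},\qquad Q\lesssim\delta^2+\int\Psi(H-n)\,d\mu, \tag{5.1}$$
$$J(E)=N|B|+O(Q),\qquad\int_{d<\rho/2}c\,r^{-n}\,d\mu=N\sigma+O(Q). \tag{5.2}$$

*Proof.* Fix a smooth cutoff $\zeta(r)$ that equals one for $|f|\le\rho/2$ and is supported in $|f|<\rho$.

**Step 1: centres and flux identities.** Consider $\int f\zeta c\,\xi\,d\mu$ as a function of the centre $z$, for $z$ near $x_i$. By the divergence theorem it is uniformly $o(1)$-close to the same expression for $B_1(x_i)$, which equals $-\frac\sigma{n+1}(z-x_i)+O(|z-x_i|^2)$. By Brouwer's theorem it vanishes at a point within $o(1)$ of $x_i$. Take that point as the new centre.

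Let $g_i$ be the push-forward of $f\zeta c\,\mu$ from the $i$-th shell to $\mathbb S^n$ under $\xi_i$. By the choice of centres, $g_i$ annihilates linear functions.

We have $Q\to0$, because $\int\zeta c\,d\mu=\int_E\operatorname{div}(\zeta\xi)\to N\sigma$. Lemma 4.1 with a small fixed $\ell$ gives $|(E\triangle\Omega)\cap\{d\ge\rho/2\}|\lesssim Q$. Hence, for a fixed Lipschitz function $y(r)$,
$$\int\zeta yc\,d\mu=N\sigma y(1)+\int_{d<\rho/2}(\chi_E-\chi_\Omega)\Big(y'+\frac{ny}r\Big)dx+O(Q).$$
The choices $y=(nr+r^{-n})/(n+1)=1+O(f^2)$ and $y=r^{-n}$ give (5.2). The choice $y=|r-r^{-n}|/(n+1)$ gives
$$|E\triangle\Omega|\lesssim\int\hat d\,d\mu+Q. \tag{5.3}$$

**Step 2: a Caccioppoli inequality.** Let $T_a$ be truncation at $\pm a$, where $a\le\rho/2$. The field $X=T_a(f)\zeta r\xi$ has
$$\operatorname{div}^TX=r\,(T_a(f)\zeta)'(1-c^2)+nT_a(f)\zeta .$$
Since $|1-rc|\le|f|+1-c$, identity (2.1) yields
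$$\int_{d<a}(1-c^2)\,d\mu\lesssim\int\min(d,a)\Big(\hat d+(1-c)\chi_{\{d<\rho\}}+|H-n|\Big)d\mu. \tag{5.4}$$

**Step 3: the linearized equation.** Let $\varphi\in C^\infty(\mathbb S^n)$ with $\|\varphi\|_{C^1}\le1$. On the $i$-th shell, evaluate $\varphi$ and its spherical derivatives at $\xi$. Where $\zeta=1$, the field $X=\zeta\varphi r\xi$ has $\operatorname{div}^TX=n\varphi-c\,\nu\cdot\nabla_S\varphi$. So (2.1) gives
$$\int\zeta\,(n\varphi fc+\nu\cdot\nabla_S\varphi)\,d\mu=O(\delta+Q).$$

Put $\tilde\zeta=r(f\zeta)'+nf\zeta=\zeta+O(|f|)$. The field $\tilde\zeta\,\nabla_S\varphi-f\zeta(\Delta_S\varphi)\xi$ is divergence free, so its flux through $\partial E$ vanishes. Moreover $|f|\,|\nu\cdot\nabla_S\varphi|\lesssim f^2+1-c$. Therefore
$$\langle g_i,\Delta_S\varphi+n\varphi\rangle=O(\delta+Q).$$

The kernel of $\Delta_S+n$ consists of the linear functions. On the orthogonal complement, its inverse maps $L^\infty$ boundedly into $C^1$, by $W^{2,p}$ estimates. By duality, the total variation of $g_i$ satisfies
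$$\|g_i\|\lesssim\delta+Q. \tag{5.5}$$

**Step 4: the first two estimates in (5.1).** Put $q=\delta+Q+\int\hat d\,d\mu\to0$ and $\ell=q^\gamma$. Then $m(\ell)\le q/\ell$, and (5.4) supplies the other hypothesis of Lemma 4.2. After multiplying $\ell$ by a constant, we have $m(\ell)\lesssim q\ell$.

Lemma 4.3 now applies with $\beta\lesssim q\ell=o(\ell^n)$. On $\Gamma_i$ we have $\hat d\le20\ell$ and $1-c\le1-c^2$. Hence (5.4) gives $Q\lesssim q\ell$. Since $\xi_i$ is injective on $\Gamma_i$, (5.5) gives
$$\int\hat d\,d\mu\lesssim\sum_i\|g_i\|+q\ell\lesssim\delta+q\ell .$$
Thus $q\lesssim\delta+o(q)$, and so $q\asymp\delta$. Together with (5.3), this proves both estimates.

**Step 5: the last estimate in (5.1).** Put $\varepsilon^2=\delta^2+\int\Psi(H-n)\,d\mu\lesssim\delta$, and now take $\ell=\delta^{1/(5n)}$. We have $m(\ell/2)\lesssim Q/\ell^2$ and $Q\lesssim\delta$. By (2.2),
$$m(\ell)\lesssim m(\ell/2)^{1/n}\big(m(\ell/2)/\ell+\varepsilon^2\big)\lesssim\delta^{1/n}\ell^{-4}(Q+\varepsilon^2)=o(Q+\varepsilon^2).$$
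Let $T=\int_{d<\rho/2}(1-c^2)\,d\mu$. Lemma 4.3 applies, since $\beta\le T+o(Q+\varepsilon^2)\lesssim\delta=o(\ell^n)$. It gives
$$\int_{d<\rho}(1-c)\,d\mu\lesssim T+o(Q+\varepsilon^2).$$
By (5.4) and $\hat d\,|H-n|\le\hat d^{\,2}+\Psi(H-n)$,
$$T\lesssim\int\hat d^{\,2}d\mu+\ell Q+m(\ell)+\varepsilon^2 .$$
Hence $Q\lesssim\int\hat d^{\,2}d\mu+\varepsilon^2$.

Finally, apply (2.2) to $\varphi=(\hat d-L'\delta)_+^2$. By Step 4, $\mu(\varphi>0)\lesssim1/L'$. So, with constants independent of $L'$,
$$\int\hat d^{\,2}d\mu\lesssim(L'\delta)^2+(L')^{-1/n}(Q+\varepsilon^2).$$
A large fixed $L'$ gives $Q\lesssim\varepsilon^2$. ∎

## 6. Balls that may touch

**Proposition 6.1.** *For every bubbling sequence, after moving the centres by $o(1)$,*
$$|E\triangle\Omega|+\big||E|-N|B|\big|+|P(E)-N\sigma|\lesssim\delta,\qquad J(E)\le N|B|+C\delta^{1+\gamma}.$$

*Proof.* **Step 1: one obstacle problem for each ball.** Fix $\rho>0$ so small that $P(G)>3n|G|$ whenever $0<|G|\le|B_{1+\rho}\setminus B_1|$. Let $F_i$ minimize
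$$P(F)-3n|F|\qquad\text{among }F\subset E\cap B_{1+\rho}(x_i).$$
Translate $x_i$ to the origin. The competitors $E\cap B_s$, with $s<1$, show that the upper limit of the minimum is at most $P(B)-3n|B|$.

Any $L^1$ limit of $F_i$ splits into a part $F'\subset B$ and a part $F''$ inside the other limit balls. Their perimeters add, since the spheres meet in finitely many points. We have $P(F')\ge(n+1)|F'|$, while $P(F'')>3n|F''|$ unless $F''$ is null. As $3n>n+1$, this forces $F'=B$ and $F''=\emptyset$. Hence
$$|F_i\triangle B_1(x_i)|\to0,\qquad P(F_i)\to\sigma .$$

Let $V(s)=|F_i\setminus B_s(x_i)|$ for $s\ge1$. Comparison with $F_i\cap B_s(x_i)$ and the isoperimetric inequality give $V^{n/(n+1)}\lesssim-2V'+3nV$ a.e. Since $V(1)\to0$, it follows that $F_i\subset B_{1+o(1)}(x_i)$.

Define the contact sets, the free boundaries, and the remainder by
$$C_i=\partial^*F_i\cap\partial^*E,\qquad W_i=\partial^*F_i\setminus C_i,\qquad Z=\partial^*E\setminus\bigcup_iC_i .$$
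Put $A=\sum_i\mathcal H^n(W_i)$. On each boundary, the functions $c_i$ are computed with that boundary's normal.

By Lemma 2.2, $H_{F_i}=H$ a.e. on $C_i$, and $H_{F_i}=3n$ a.e. on $W_i$. The field $x-x_i$ in (2.1) gives
$$P(F_i)-(n+1)|F_i|=2\int_{W_i}(x-x_i)\cdot\nu+O(\delta). \tag{6.1}$$
The left side tends to zero. On $\partial^*F_i$, the function $(x-x_i)\cdot\nu$ is at most $1+o(1)$ and has mean $1+o(1)$, so it tends to one in $L^1$. Thus $A\to0$.

Put $q=\delta+A$. Each $F_i$ is a bubbling sequence with one ball and error $O(q)$. Apply Proposition 5.1 to it, and take the resulting centre as $x_i$. With $\ell=Lq^\gamma$, that proposition and Lemma 4.1 give
$$\int_{\partial^*F_i}(f_i^2+1-c_i)+\mathcal H^n(\partial^*F_i\cap\{|f_i|>\ell\})+\big|J(F_i)-|B|\big|\lesssim q\ell, \tag{6.2}$$
$$|F_i\triangle B_1(x_i)|\lesssim q,\qquad|(F_i\triangle B_1(x_i))\cap\{|f_i|>3\ell\}|\lesssim q\ell^2, \tag{6.3}$$
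$$\int_{\partial^*F_i\cap\{|f_i|\le\ell\}}c_i(1+f_i)^{-n}=\sigma+O(q\ell). \tag{6.4}$$
These estimates persist when $\ell$ is increased by a constant factor.

For $i\ne k$, on $C_i\cap C_k$ we have $\xi_i+\xi_k=o(1)$ by (4.1). So $\min(c_i,c_k)\le1/2$ there, and (6.2) gives
$$\mu(C_i\cap C_k)\lesssim q\ell. \tag{6.5}$$

**Step 2: $A+\mu(Z)\lesssim\delta$.** The set $E'=E\setminus\bigcup_iF_i$ has volume $o(1)$. It has density zero on each $C_i$, so $P(E')\le A+\mu(Z)$. By the isoperimetric inequality, $|E'|=o(A+\mu(Z))$.

Also $m(1)\le\mu(Z)$ and $m(1)\to0$. So (2.2) gives $m(2)=o(\mu(Z)+\delta)$.

Each component of $\{\operatorname{dist}(\cdot,\Omega)<3\}$ has diameter at most $8N$ and lifts to Euclidean space. On it use the field $x-z$, where $z$ is one of its centres, cut off between distances $2$ and $3$ from $\Omega$. Then (2.1) gives
$$P(E)-(n+1)|E|=O(\delta)+o(A+\mu(Z)). \tag{6.6}$$

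By (6.2) and Cauchy–Schwarz, the right sides of (6.1) sum to $2A+O(\delta)+o(q)$. By (6.5),
$$\sum_iP(F_i)=P(E)-\mu(Z)+A+o(q).$$
Moreover $\sum_i|F_i|\ge|E|-|E'|$. Summing (6.1) and using (6.6), we find
$$2A\le A-\mu(Z)+O(\delta)+o(A+\mu(Z)).$$
This proves the claim. In particular $q\asymp\delta$.

**Step 3: overlaps.** Let $i\ne k$. Up to a null set, the boundary of $F_i\cap F_k$ lies in $W_i\cup W_k\cup(C_i\cap C_k)$. Hence $P(F_i\cap F_k)\lesssim\delta$.

Suppose $|x_i-x_k|<2-10\ell$. Then $B_{1-3\ell}(x_i)\cap B_{1-3\ell}(x_k)$ contains a cylinder of height $\ell$ and radius $\sqrt\ell$. By (6.3), $F_i\cap F_k$ fills most of this cylinder. Slicing parallel to its axis gives $P(F_i\cap F_k)\gtrsim\ell^{n/2}$. This is impossible for large $j$, because $\gamma n/2<1$.

So $|x_i-x_k|\ge2-10\ell$. By (6.3), $F_i\cap F_k$ lies in a slab of width $16\ell$, except for a volume $O(\delta\ell^2)$. Slicing again gives $|F_i\cap F_k|\lesssim\delta\ell$. Therefore
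$$|E|\ge\sum_i|F_i|-C\delta\ell. \tag{6.7}$$
The first assertion of the proposition follows from (6.3), (6.6), (6.7) and $|E'|\lesssim\delta$. Now replace $\ell$ by $10\ell$, so that $|x_i-x_k|\ge2-\ell$.

**Step 4: tilt of the remainder.** Subtract the identities (2.1) for all the $F_k$ from the identity for $E$. The contact parts cancel, apart from repetitions. Put $W_k'=W_k\cup(C_k\cap\bigcup_{p<k}C_p)$, a set of area $O(\delta)$. We obtain
$$\int_Z\operatorname{div}^TX=\sum_k\int_{W'_k}\operatorname{div}^TX+O(\delta\|X\|_\infty).$$

For fixed $L$, take $X=T_{L\ell}(f_i)\,\zeta(1+f_i)\,\xi_i$, where $\zeta$ is the cutoff of §5. Then
$$\operatorname{div}^TX=\chi_{\{|f_i|<L\ell\}}(1-c_i^2)+O_L(\ell).$$
On $W_k'\cap\{|f_i|<L\ell,\ |f_k|\le\ell\}$ we have $1-c_i^2\lesssim_L1-c_k+\ell$, by (4.1). So (6.2) yields
$$\int_{Z\cap\{|f_i|<L\ell\}}(1-c_i^2)\,d\mu\lesssim_L\delta\ell. \tag{6.8}$$

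The estimates (6.8) and $\mu(Z)\lesssim\delta$ on $Z$, together with (6.2) on the contact sets, verify the hypotheses of Lemma 4.2 for $E$. After increasing $\ell$ by a constant factor, $m(\ell)\lesssim\delta\ell$. The same estimates then allow us to apply Lemma 4.3 with $\beta\lesssim\delta\ell$. Let $\Gamma_i$ be the resulting sheets of $\partial E$.

**Step 5: comparison of areas.** By (4.1), a point with $|f_i|\le\ell$ and $c_i>0$ cannot lie in $\Gamma_k$ for $k\ne i$. So (6.2) and Lemma 4.3 give $\mu(C_i\setminus\Gamma_i)\lesssim\delta\ell$.

Injectivity of $\xi_i$ and the area formula give $\int_{\Gamma_i}c_i(1+f_i)^{-n}\le\sigma$. Subtracting (6.4), we get
$$\int_{Z\cap\Gamma_i}c_i(1+f_i)^{-n}\le\mathcal H^n(W_i)+C\delta\ell .$$
The integrand is at least $1-(1-c_i^2)-C\ell$. Summing over $i$ and using (6.8) gives $\mu(Z)\le A+C\delta\ell$. Hence
$$P(E)\le\sum_iP(F_i)+C\delta\ell .$$
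With (6.7) and (6.2), this yields $J(E)\le\sum_iJ(F_i)+C\delta\ell\le N|B|+C\delta^{1+\gamma}$. ∎

**Proof of Theorem 2.** We argue by contradiction. In a contradicting sequence, any vanishing $\delta_j$ may be replaced by a sufficiently small positive number.

Suppose (a) fails for $R_0=C=j$ and $\delta_0=1/j$, for every $j$. By Proposition 3.2, a rescaled subsequence is bubbling. Proposition 6.1 gives $(\lambda/n)^{n+1}v=N|B|+O(\delta)$, so $\lambda=n/r_N+O(\delta)$. Scaling back, it also gives the other two estimates in (a). This contradiction proves (a).

Decrease $\delta_0$ so that $N$ is bounded and is uniquely determined by $P(E)$. Increase $R_0$ so that the rescaled tori have side at least $20N$. By (a), every sequence with $\delta\to0$ now has a rescaled bubbling subsequence, even if its tori have bounded sides.

The perimeter of $N$ disjoint equal balls of total volume $V$ is
$$N|B|+nV+O\big((V-N|B|)^2\big).$$
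So, after rescaling, $P(E)-P_N=J(E)-N|B|+O(\delta^2)$.

By (a), any sequence violating (b) or (c) with constants tending to infinity has $\delta\to0$. Here we use $\delta^2\lesssim\int\Psi(H-\lambda)\,d\mu$, which follows from Cauchy–Schwarz. Proposition 6.1 with $\gamma=\theta-1$ now proves (b), and Proposition 5.1 proves (c). ∎

## 7. The Mullins–Sekerka dissipation

The dissipation in (MS) controls $\nabla u$ in the bulk. The next lemma converts this into control on the interface, in every dimension.

**Lemma 7.1.** *Let $\mathcal D$ be a smooth bounded domain or a torus of side at least $20$. Let $E\Subset\mathcal D$ be admissible, with $|E|=v\in(0,|\mathcal D|)$ and $P(E)\le M$. Suppose $H=u$ on $\partial^*E$, where $u\in H^1(\mathcal D)$ is locally Lipschitz and $\|\nabla u\|_2\le1$. If $\lambda$ is the mean of $u$, then*
$$\int\Psi(H-\lambda)\,d\mu\le C(\mathcal D,v,M)\,\|\nabla u\|_2^2 .$$

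*Proof.* Put $z=u-\lambda$. In the case of a domain, extend $z$ to $\mathbb R^{n+1}$. In both cases $\|z\|_{H^1}\lesssim\|\nabla u\|_2$. Identity (2.1) reads
$$\int\operatorname{div}^TX\,d\mu=\lambda\int_E\operatorname{div}X+\int_E\operatorname{div}(zX). \tag{7.1}$$
The subsets of $\mathcal D$ with volume $v$ and perimeter at most $M$ form a compact family in $L^1$. So one of finitely many fixed fields in $C_c^1(\mathcal D)$ satisfies $\int_E\operatorname{div}X>1$. Hence $|\lambda|\lesssim1$.

Let $\Theta^*(x)=\sup_{r\le1}r^{-n}\mu(B_r(x))$. The field
$$X(y)=\big(\max(|y-x|,r)^{-n}-1\big)_+(y-x)$$
satisfies $\operatorname{div}^TX\ge nr^{-n}\chi_{B_r(x)}-n$. By (7.1), $\Theta^*\lesssim1+g$, where
$$g(x)=\int_{B_1(x)}\frac{|z(y)|+|\nabla z(y)|}{|x-y|^n}\,dy .$$
The kernel is integrable in dimension $n+1$, so $\|g\|_2\lesssim\|z\|_{H^1}$.

Put $\varphi=\Psi(z)$, and let $G=\{\varphi>s\}$ be a superlevel set of finite perimeter. Each $x\in G\cap\partial E$ is interior to $G$. Either $G$ fills exactly half of some $B_r(x)$ with $r\le1/10$, or it fills more than half of $B_{1/10}(x)$. In both cases some $r\le1/10$ satisfies
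$$r^n\lesssim P(G;B_r(x))+|G\cap B_r(x)| .$$
Also $\mu(B_{5r}(x))\le(6r)^n\inf_{B_r(x)}\Theta^*$. Vitali's lemma gives
$$\mu(G)\lesssim\int\Theta^*\,d|D\chi_G|+\int_G\Theta^*\,dx .$$

Integrate in $s$ and use the coarea formula. Since $|\nabla\varphi|+\varphi\lesssim\min(1,|z|)(|\nabla z|+|z|)$, we obtain
$$\int\varphi\,d\mu\lesssim\int(|\nabla\varphi|+\varphi)(1+g)\,dx\lesssim\int(|\nabla z|+|z|)(|z|+g)\,dx\lesssim\|\nabla u\|_2^2 .\qquad∎$$

## 8. Proof of Theorem 1

**The discrete estimates.** Consider first the flat flows. In both schemes the second term of the functional is locally Lipschitz with respect to $|F\triangle F'|$. Volume-fixing variations [Ma, Lemma 17.21] therefore show that the minimizers are admissible.

Put $D_k=(P(E_{k-1})-P(E_k))/h\ge0$. For $k\ge2$ we claim that, for suitable $\lambda_k$,
$$\|\chi_{E_k}-\chi_{E_{k-1}}\|\le Ch\sqrt{D_k},\qquad\int_{\partial^*E_k}\Psi(H-\lambda_k)\le CD_k\quad\text{if }D_k\le\tfrac12. \tag{8.1}$$

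For (MS), the Euler–Lagrange equation is $H=u_k$, where $\Delta u_k=(\chi_{E_k}-\chi_{E_{k-1}})/h$. Comparison with $E_{k-1}$ gives $\|\nabla u_k\|_2^2\le2D_k$. This is the first estimate, and Lemma 7.1 gives the second.

For (VP), it is proved in [Ju, §4] that
$$\int_{\partial^*E_k}(H-\lambda_k)^2\le CD_k,\qquad|E_k\triangle E_{k-1}|\le C\Big(lM+\frac{h^2D_k}l\Big)\quad(0<l\le\sqrt h).$$
Take $l=h\sqrt{D_k/M}$, which is allowed since $hD_k\le M$. This proves (8.1).

**The limiting energy.** By Helly's theorem, we may assume that $P(E^h(t))$ converges to a nonincreasing function $p(t)\ge P(E(t))$. Summing the first estimate in (8.1) gives
$$\|\chi_{E(t)}-\chi_{E(s)}\|^2\le C(t-s)\big(p(s)-p(t)\big)\qquad(0<s<t). \tag{8.2}$$

For $t\ge s+1$, let $E^h_{s,t}$ be a step between the times $s$ and $t$ with the least $D_k$. Up to errors that vanish as $h\to0$, this set has three properties:

- its value of $D_k$ is at most $(p(s)-p(t))/(t-s)$;
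- its perimeter lies between $p(t)$ and $p(s)$;
- its distance from $E(s)$ obeys the bound in (8.2).

In case (A), put $p(t)=P(E(t))$. Then $-p'=\|\nabla u\|_2^2$ and $\|\partial_t\chi_E\|\le\|\nabla u\|_2$, so (8.2) holds. The mean value theorem selects a time slice with the same three properties, with $-p'$ in place of $D_k$. Lemma 7.1 applies to this slice. The rest of the proof is the same in all three cases.

Apply Theorem 2(a) to $E^h_{s,s+1}$, letting $h\to0$ and then $s\to\infty$. This shows that $p(t)\downarrow P_N$ for some $N$. For large $s$, all the selected sets correspond to this same $N$. Put $\mathcal E(t)=p(t)-P_N\ge0$.

**Convergence and its rate.** Theorem 2(b), applied to $E^h_{s,2s}$, gives
$$\mathcal E(2s)\le C\big(\mathcal E(s)/s\big)^{\theta/2}\qquad\text{for large }s.$$
Put $\alpha=(\theta-1)/(2-\theta)$ and $y_k=2^{k(1+2\alpha)}\mathcal E(2^k)$. Then $y_{k+1}\le Cy_k^{\theta/2}$ for large $k$. Since $\theta<2$, the sequence $y_k$ is bounded. Hence $\mathcal E(t)\le Ct^{-1-2\alpha}$.

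Summing (8.2) over dyadic intervals shows that $\chi_{E(t)}$ converges in norm, with error $O(t^{-\alpha})$. As $\theta\uparrow n/(n-1)$, the exponent $\alpha$ increases to $1/(n-2)$, or to infinity if $n=2$. In cases (A) and (B), compactness in $BV$ turns convergence in norm into convergence in $L^1$. So in every case the limit is a set $E_\infty$ of volume $v$.

By Theorem 2(a) for $E^h_{s,s+1}$, the set $E_\infty$ is an $L^1$ limit of unions of $N$ balls of radius $r_N$. It is therefore such a union, and the balls are disjoint because $|E_\infty|=v$. Lower semicontinuity and $P(E(t))\le p(t)$ give $P(E(t))\to P_N$.

**Exponential convergence.** Suppose that no two limiting balls touch. For large $s$ and small $h$, the sets $E^h_{s,s+1}$ are close to $E_\infty$ in $L^1$. So they satisfy the separation hypothesis of Theorem 2(c) with a fixed $\kappa$. Therefore
$$\mathcal E(s+1)\le C\big(\mathcal E(s)-\mathcal E(s+1)\big).$$
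Thus $\mathcal E$ decays exponentially, and (8.2) gives exponential convergence of $\chi_{E(t)}$.

Finally, $P_N\le P(E(0))$. So $P(E(0))<P_2$ forces $N=1$. ∎
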